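\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\av}{\mathbf a}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}

\title{Beyond balls: the rate $1/n$ in the central limit theorem\\ for smooth functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_n$ be a normalized sum of $n$ i.i.d.\ random elements of a Hilbert space with a finite fourth moment. Let $F$ be a smooth functional whose Hessian, measured against the covariance, has at least $36$ eigenvalues bounded away from zero. We prove that the one-term Edgeworth expansion approximates the distribution function of $F(W_n)$ with error at most $C/n$. The constant is dimension-free, no Cram\'er condition is imposed, and the order is optimal. Under a non-degeneracy assumption on the Hessian alone, this rate was known only for quadratic $F$. We deduce the rate $1/n$ in Wilks' theorem for arbitrary, possibly discrete, data and in the central limit theorem for smooth symmetric convex bodies of positive curvature. We also extend Gaussian comparison and anti-concentration bounds for balls to non-Gaussian sums and non-quadratic functionals.
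\end{abstract}

\section{Introduction}

Many statistics are, to a first approximation, the squared norm of a Gaussian element. Calibrating a test or a confidence set by this approximation involves three errors: the Gaussian parameters are not exact, the underlying sum is not Gaussian, and the acceptance region is not a ball. G\"otze, Naumov, Spokoiny and Ulyanov \cite{GNSU} gave dimension-free bounds for the first error. For centred balls the second is known to be of order $1/n$, much smaller than the Berry--Esseen order $n^{-1/2}$. This gain is lost if the third error is treated as a remainder, since the cubic term of a typical statistic is itself of order $n^{-1/2}$.

This paper shows that the rate $1/n$ does not depend on the quadratic structure. It holds for every smooth functional that is curved in sufficiently many directions, for every law of the summands with four moments, and with a constant that does not involve the dimension; see Theorem~\ref{main}.

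For centred balls in $\R^p$, Esseen \cite{Es} obtained the rate $n^{-p/(p+1)}$, and G\"otze \cite{Go79} obtained $n^{-1+\epsilon}$ in Hilbert space. The optimal order $1/n$ for quadratic forms was reached by Bentkus and G\"otze \cite{BG97} for $p\ge9$ and by G\"otze and Zaitsev \cite{GZ} for $p\ge5$. It was extended to $U$-statistics of degree two in \cite{BG99}. Recently Naumov, Samsonov, Spokoiny and Ulyanov \cite{NSSU} found its dependence on the effective rank. They list the control of non-linear remainders among the steps still needed for likelihood-based inference.

Less is known when the boundary is not a quadric. Over all convex sets the right order is $n^{-1/2}$; see \cite{Li,Zh} for the dimension-free form of that bound. For smooth convex bodies of positive curvature, Matthes \cite{Ma} proved the analogue of Esseen's estimate. The bounds for ``almost quadratic'' goodness-of-fit statistics in \cite{UZ,PU} also have exponents below one. The closest earlier result is that of G\"otze \cite{Go89} on smooth functionals in Banach spaces, where non-degeneracy of the $k$th derivative yields an expansion with remainder $O(n^{-k/2+\epsilon})$. A condition on the Hessian thus gives $n^{-1+\epsilon}$. To reach $1/n$ one had to assume a non-degenerate third derivative, or a Cram\'er condition on the summands as in \cite{CG}.

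The obstacle lies at frequencies of order $n$, where the characteristic function may have high peaks. For a quadratic form $Q$, these are controlled by the multiplicative inequality of \cite{BG97}, which bounds the product of the values of a characteristic function at two points. That inequality rests on the fact that $Q(y+b)-Q(y)$ is affine in $y$. We borrow the product, and the reduction to random signs, from \cite{BG97}, but apply them to \emph{conditional} characteristic functions on all scales. The sample is revealed gradually, and a frequency is discarded as soon as the conditional characteristic function becomes small there. We show that, near a given level surface, the surviving frequencies form fewer and shorter clusters at each step, and that the costs of the steps form a geometric series. No geometry of numbers is used.

Applications are described in Section~\ref{appl}, and the results are stated in Section~\ref{results} and proved in Section~\ref{proofs}. The two appendices contain estimates of a more classical type. They are probabilistic versions of van der Corput's second derivative test and use the splitting into blocks familiar from \cite{Go79,Go89}.

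\subsection{Application examples}\label{appl}

\subsubsection{Wilks' theorem}

Let $Y,Y_1,\dots,Y_n$ be i.i.d.\ observations and let $L(\theta)=\sum_i\ell(\theta,Y_i)$ be a log-likelihood on a closed ball $\Theta\subset\R^p$. The model may be misspecified. Suppose that $\ell(\cdot,Y)$ has a finite fourth moment in a Sobolev space $\HH=W^{s,2}(\Theta)$ of sufficiently high order. Suppose also that $\bar\ell=\E\ell(\cdot,Y)$ has a unique maximum at an interior point $\theta^*$, with $D^2=-\nabla^2\bar\ell(\theta^*)$ positive definite. The likelihood ratio statistic is
\[
2\bigl\{\max_\Theta L-L(\theta^*)\bigr\}=n\,h(L/n-\bar\ell),\qquad
h(y)=2\max_\Theta(\bar\ell+y)-2(\bar\ell+y)(\theta^*).
\]
By the implicit function theorem, $h$ has as many bounded derivatives near $0\in\HH$ as we need, and $h(y)=\|D^{-1}\nabla y(\theta^*)\|^2+O(\|y\|^3)$. If $V=\operatorname{Var}\nabla\ell(\theta^*,Y)$ has rank at least $36$, Corollary~\ref{wilks} gives
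\[
\sup_z\Bigl|\P\bigl(2\{\max_\Theta L-L(\theta^*)\}\le z\bigr)-\P(\|Z\|^2\le z)\Bigr|\le\frac Cn,
\qquad Z\sim\mathcal N(0,D^{-1}VD^{-1}).
\]
In a correctly specified regular model $V=D^2$, so the usual $\chi^2_p$ confidence set has coverage error $O(1/n)$. The observations may be discrete.

\subsubsection{Other almost quadratic statistics}

The same corollary gives the rate $1/n$ for every power divergence statistic of a multinomial sample with at least $37$ cells of positive probability. It applies to Hotelling's $T^2$ in dimension $p\ge36$ when the observations have a non-singular covariance and eight moments, because $T^2/n$ is a smooth function of the first two sample moments.

\subsubsection{Central limit theorem for convex bodies}

Let $K\subset\R^p$, $p\ge36$, be a symmetric convex body with smooth boundary of positive Gaussian curvature. Let $W_n$ be a normalized sum of centred i.i.d.\ vectors with four moments and a non-singular covariance, and let $G$ be its Gaussian limit. By Corollary~\ref{convex},
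\[
|\P(W_n\in K)-\P(G\in K)|\le C/n .
\]
This replaces the exponent $p/(p+1)$ of \cite{Ma} by the optimal one.

\subsubsection{Bootstrap validity}

An empirical distribution never satisfies Cram\'er's condition. Our bounds apply to it, since they depend on a law only through its fourth moment and its covariance. Let $F$ be even and satisfy the conditions of Theorem~\ref{main}. Let $W_n^*$ be Efron's bootstrap version of $W_n$ and let $\widehat\Sigma$ be the sample covariance. By Corollary~\ref{compar} and the law of large numbers, with probability tending to one,
\[
\sup_z\bigl|\P(F(W_n-\av)\le z)-\P^*(F(W_n^*)\le z)\bigr|\le C\bigl(\|\widehat\Sigma-\Sigma\|_1+\|\av\|^2+n^{-1}\bigr).
\]
Here $\av$ plays the role of the modelling bias in \cite{GNSU}.

\section{Main results}\label{results}

Let $\HH$ be a real separable Hilbert space. We write $\mu_k(A)$ for the $k$th largest singular value of an operator $A$, and $\|A\|_1$ for its nuclear norm. The Fr\'echet derivative $F^{(k)}(x)$ is a $k$-linear form with the usual operator norm. We identify $F'(x)$ with a vector and $F''(x)$ with a self-adjoint operator. The letter $r$ denotes an absolute constant, fixed in Section~\ref{proofs}.

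Let $X,X_1,X_2,\dots$ be i.i.d.\ in $\HH$ with covariance operator $\Sigma$, and
\begin{equation}\label{mom}
\E X=0,\qquad \E\|X\|^4\le\beta .
\end{equation}
Put $W_n=n^{-1/2}(X_1+\dots+X_n)$, and let $G\sim\mathcal N(0,\Sigma)$ be independent of $X$. We consider real functionals $F\in C^r(\HH)$ such that, for some $B,\kappa>0$ and all $x\in\HH$,
\begin{gather}
\|F'(0)\|\le B,\qquad \|F^{(k)}(x)\|\le B\quad(2\le k\le r),\label{smooth}\\
\mu_{36}\bigl(\Sigma^{1/2}F''(x)\Sigma^{1/2}\bigr)\ge\kappa .\label{curv}
\end{gather}
The Hessian may be indefinite, and the directions in which it is non-degenerate may depend on $x$. The Edgeworth correction is defined by
\begin{equation}\label{edge}
\cE(z)=\frac{\ii}{2\pi}\int_\R e^{-\ii\tau z}\,\widehat\cE(\tau)\,\frac{d\tau}\tau,\qquad
\widehat\cE(\tau)=\frac16\,\E\,(e^{\ii\tau F})'''(G)[X,X,X].
\end{equation}
It vanishes if $F$ is even or if $X$ is symmetric. If $\HH=\R^p$ and $G$ has a density $\varphi$, it is the usual term $-\frac16\int_{F\le z}\E\varphi'''(x)[X,X,X]\,dx$.

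\begin{theorem}\label{main}
Assume \eqref{mom}--\eqref{curv}. There is a constant $C$, depending only on $\beta$, $B$ and $\kappa$, such that for all $n\ge1$
\begin{equation}\label{mainbound}
\sup_{z\in\R}\Bigl|\P(F(W_n)\le z)-\P(F(G)\le z)-n^{-1/2}\cE(z)\Bigr|\le\frac Cn .
\end{equation}
The integral in \eqref{edge} converges absolutely, and the functions $\P(F(G)\le z)$ and $\cE(z)$ have derivatives bounded by $C$.
\end{theorem}

The bound is uniform in $F$, so $F$ may depend on $n$. This covers smooth functions of a sample mean. For them all terms of order $n^{-1/2}$ cancel, without any symmetry assumption.

\begin{corollary}\label{wilks}
Assume \eqref{mom}. Let $h$ be a measurable function on $\HH$ that has $r$ bounded continuous derivatives in a neighbourhood of $0$. Suppose that $h(0)=0$, $h'(0)=0$ and $\mu_{36}(\Sigma^{1/2}h''(0)\Sigma^{1/2})\ge\kappa$. Then
\[
\sup_z\Bigl|\P\Bigl(n\,h\Bigl(\frac{X_1+\dots+X_n}n\Bigr)\le z\Bigr)-\P\bigl(\tfrac12h''(0)[G,G]\le z\bigr)\Bigr|\le\frac{C(h,\beta,\kappa)}n .
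\]
\end{corollary}

Next let $K\subset\HH$ be a bounded closed convex set with $0$ in its interior, and let $\|\cdot\|_K$ be its gauge. Call $K$ \emph{regular} if $\|\cdot\|_K^2$ is of class $C^r$ outside $0$, its derivatives are bounded on the unit sphere, and its Hessian is uniformly positive definite there. In $\R^p$ this holds whenever $\partial K$ is smooth and has positive Gaussian curvature.

\begin{corollary}\label{convex}
Let $K$ be regular and symmetric. If \eqref{mom} holds and $\mu_{36}(\Sigma)\ge\kappa$, then
\[
\sup_{t\ge1}|\P(W_n\in tK)-\P(G\in tK)|\le C(K,\beta,\kappa)/n .
\]
Without symmetry, the same bound holds once the Edgeworth correction is subtracted.
\end{corollary}

For Gaussian elements and $F=\|\cdot\|^2$, the next two bounds are Corollary~2.3 and Theorem~2.7 of \cite{GNSU}, where the constants are explicit. Passing to arbitrary sums costs only the term $1/n$.

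\begin{corollary}[Comparison]\label{compar}
Let $F$ be even and satisfy \eqref{smooth}. Let $W_n$ and $\widetilde W_n$ be built from two laws, with covariances $\Sigma$ and $\widetilde\Sigma$, that both satisfy \eqref{mom} and \eqref{curv}. Then for every $\av\in\HH$
\[
\sup_z\bigl|\P(F(W_n-\av)\le z)-\P(F(\widetilde W_n)\le z)\bigr|\le C(\beta,B,\kappa)\bigl(\|\Sigma-\widetilde\Sigma\|_1+\|\av\|^2+n^{-1}\bigr).
\]
\end{corollary}

\begin{corollary}[Anti-concentration]\label{band}
Under \eqref{mom}--\eqref{curv}, for every $\delta\ge0$,
\[
\sup_z\P\bigl(z\le F(W_n)\le z+\delta\bigr)\le C(\beta,B,\kappa)\,(\delta+n^{-1}).
\]
\end{corollary}

The source of the rate $1/n$ is the following estimate for high frequencies. We state it for bounded summands and unnormalized sums. Let $\xi,\xi_1,\xi_2,\dots$ be i.i.d.\ with $\E\xi=0$, $\|\xi\|\le M$ and covariance $\Sigma_\xi$. Put $S_l=\xi_1+\dots+\xi_l$, $S=S_n$ and $R=\sqrt n$. For $f(x)=nF(x/\sqrt n)$, the conditions on the derivatives of order at least two become
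\begin{equation}\label{adm}
\|f^{(k)}(x)\|\le BR^{2-k}\quad(2\le k\le r),\qquad
\mu_{36}\bigl(\Sigma_\xi^{1/2}f''(x)\Sigma_\xi^{1/2}\bigr)\ge\kappa,\qquad x\in\HH .
\end{equation}
These conditions are preserved when $f$ is translated and when $R$ is decreased.

\begin{theorem}\label{high}
Let $f$ satisfy \eqref{adm} and put $\rho=1+\|f'(0)\|/R$. Let $\omega$ be a smooth function supported in $[n^{-1/5},1]$, with $|\omega^{(k)}(t)|\le t^{-1-k}$ for $0\le k\le6$. Then
\[
\sup_z\Bigl|\int\omega(t)\,\E e^{\ii t(f(S)-z)}\,dt\Bigr|\le C(M,B,\kappa)\,\frac{\rho^2}n .
\]
\end{theorem}

In contrast to the usual form of Esseen's inequality, the modulus stands outside the integral. This allows us to work near the surface $\{f=z\}$, which supplies one of the two factors $n^{-1/2}$.

Let us finally discuss sharpness. Take $F=\|\cdot\|^2$ and let $X$ be uniform on $\{-1,1\}^{36}$. Then $nF(W_n)$ is an integer, and $\P(F(W_n)\le72)\ge1/2$. Hence $F(W_n)$ has an atom of mass at least $1/(144n+2)$. The approximating function is continuous, so the order $1/n$ in \eqref{mainbound} cannot be improved. Some curvature is necessary: for $X$ uniform on $\{-1,1\}^4$, the error on balls is not $O(1/n)$; see \cite[Section~3]{NSSU}. Thus the least number that can replace $36$ is at least $5$. We do not determine it. We also do not track the dependence of $C$ on $\beta,B,\kappa$, and we do not treat functionals whose Hessian degenerates on a small set.

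\section{Proofs of the main results}\label{proofs}

Fix
\[
\eps=1/100,\qquad r_0=2000,\qquad r=r_0+6 .
\]
The constants $C,c>0$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on the parameters named in the statement being proved. All the bounds are trivial for bounded $n$, so we assume that $n$ is large.

We realize the bounded summands as
\[
\xi_i=u_i+\eta_iv_i,\qquad u_i=\tfrac12(\xi_i'+\xi_i''),\qquad v_i=\tfrac12(\xi_i'-\xi_i''),
\]
where $\xi_i',\xi_i''$ are copies of $\xi$, the $\eta_i$ are uniform random signs, and all of these are independent. For $\alpha\in\HH$ put
\[
q(\alpha)=\bigl(\E\sin^2\langle\alpha,v_1\rangle\bigr)^{1/2}.
\]
Then $|q(\alpha)-q(\alpha')|\le M\|\alpha-\alpha'\|$. We use Hoeffding's inequality in Hilbert space \cite{Pi}:
\begin{equation}\label{hoef}
\P(\|S_l\|>L\sqrt l\,)\le2\exp\bigl(-L^2/(2M^2)\bigr).
\end{equation}
Two facts from Appendix~\ref{tech} are central. Lemma~\ref{lin} says that an almost linear phase with gradient $\alpha$ averages out unless $q(\alpha)$ is small. Lemma~\ref{spread} says that this rarely happens for the gradient of a curved function at a random point.

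\begin{proof}[Proof of Theorem~\ref{high}]
Fix $z$. Let $\chi$ be smooth and supported in $[-1,1]$, with $\sum_{k\in\Z}\chi(\cdot-k)=1$. For $\gamma\in R^{-1}\Z$ put
\[
Z_\gamma=\int\omega(t)\,\chi(R(t-\gamma))\,e^{\ii t(f(S)-z)}\,dt .
\]
We have to bound $\E\sum_\gamma Z_\gamma$. Note that $Z_\gamma=0$ unless $\frac12n^{-1/5}\le\gamma\le2$. For such $\gamma$, the trivial bound and six integrations by parts give
\begin{equation}\label{Zb}
|Z_\gamma|\lesssim\frac{\zeta}{R\gamma},\qquad \zeta=\bigl(1+|f(S)-z|/R\bigr)^{-6}.
\end{equation}

\medskip\noindent\emph{Step 1: scales.}
When an integer $j$ is fixed, we write $N=2^j$. Put $\nu_j=N^{1+2\eps}/R$, so that $\nu_j\le\nu_{j+1}\le4\nu_j$. Let $J$ be the least integer with $\nu_J\ge2^{-J}$. Then
\begin{equation}\label{scales}
N^{2+2\eps}<R\quad(j<J),\qquad \nu_J\le8\cdot2^{-J}\le8n^{-1/(4+4\eps)}<\tfrac12n^{-1/5}.
\end{equation}
Let $j_0$ be a sufficiently large constant. For $j_0\le j<J$ choose disjoint sets $I_j\subset\{1,\dots,n\}$ with $|I_j|=N^2$. Together they contain at most $2R$ indices.

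Let $x_j$ be the sum of the $\xi_i$ over $i\notin I_{j_0}\cup\dots\cup I_j$, and let $\cG_j$ be the $\sigma$-field generated by the triples $(u_i,v_i,\eta_i)$ with these indices. Let $\cF_j$ be generated by $\cG_j$ and the pairs $(u_i,v_i)$, $i\in I_j$. Information grows as $j$ decreases:
\[
\cF_{j+1}\subset\cG_j\subset\cF_j .
\]
Put $\phi_j(t)=\E[e^{\ii tf(S)}\mid\cF_j]$.

\medskip\noindent\emph{Step 2: localization.}
Define the event
\[
\cL_j=\bigl\{\|x_j\|\le N^\eps R,\ \ |f(x_j)-z|\le\rho N^{1+3\eps}R\bigr\}\in\cG_j .
\]
We claim that
\begin{equation}\label{loc}
\P(\cL_j)\lesssim\frac{\rho N^{1+3\eps}}R,\qquad \E\zeta\lesssim\frac1R,\qquad \E[\zeta;\cL_j^c]\lesssim\frac{N^{-4}}R .
\end{equation}
The first bound follows from the concentration estimate \eqref{conc}. Summing \eqref{conc} over intervals of length $R$ shows that $\zeta^{1/3}$ has expectation $O(1/R)$, even conditionally on any set of at most $4n/5$ summands. This gives the second bound.

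For the third, split $x_j$ into two sums of nearly equal length. Consider the three events that the first of these sums exceeds $N^\eps R/2$ in norm, that the second does, and that $\|S-x_j\|>N^{1+\eps}$. Each has probability $O(N^{-4})$ by \eqref{hoef} and depends on at most $4n/5$ summands. So each contributes $O(N^{-4}/R)$. Outside these events, $\|x_j\|\le N^\eps R$ and $|f(S)-f(x_j)|\lesssim\rho N^{1+2\eps}R$. If $\cL_j$ fails nevertheless, then $|f(S)-z|\ge NR$, and hence $\zeta\le N^{-4}\zeta^{1/3}$. This proves \eqref{loc}.

\medskip\noindent\emph{Step 3: a two-point estimate.}
For $j_0\le j<J$ and $\nu_j<\sigma<1/N$ put
\[
\Pi_j(\sigma)=\sup\bigl\{|\phi_j(t)\phi_j(t+s)|:\ |t|\le3,\ |s-\sigma|\le2/R\bigr\}.
\]
We prove that
\begin{align}
\E[\Pi_j(\sigma)\mid\cG_j]&\lesssim\rho N^{-16+74\eps}\quad\text{on }\cL_j, &&\text{if }\sigma\ge1/(2N),\label{far}\\
\E[\Pi_j(\sigma);\cL_j]&\lesssim\rho^2N^{-12+79\eps}/R, &&\text{if }\sigma\le4\nu_j .\label{near}
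\end{align}
Note that $\sigma/2\le s\le2\sigma$ in the supremum. Write $x=x_j$.

Let $S'$ be a copy of $S$ that is conditionally independent of it given $\cF_j$. It has new signs $\eta_i'$ on $I_j$ and new summands on $I_{j_0},\dots,I_{j-1}$. Let $\mathcal A=\{i\in I_j:\eta_i=\eta_i'\}$. This random set is independent of all the triples $(u_i,v_i,\eta_i)$. Put $m=\lceil N^{1-2\eps}\rceil$. Let $Y_1$ be the sum of the $\xi_i$ over the first $m$ indices of $\mathcal A$, and let $Y_2$ be the sum over the other indices of $\mathcal A$. Then
\[
S=x+Y_1+Y_2+b,\qquad S'=x+Y_1+Y_2+b' .
\]
Given $\mathcal A$, the four objects $x$, $Y_1$, $Y_2$ and $(b,b')$ are built from independent sets of variables. Each of $b,b'$ is then distributed as a sum of at most $2N^2$ copies of $\xi$. The event
\[
\mathcal O=\bigl\{|\mathcal A|\ge N^2/4,\ \ \|b\|\le N^{1+\eps},\ \ \|b'\|\le N^{1+\eps}\bigr\}
\]
is independent of $\cG_j$, and $\P(\mathcal O^c)\lesssim N^{-20}$. We have
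\begin{gather}
\phi_j(t+s)\overline{\phi_j(t)}=\E\bigl[e^{\ii s\,g_{t,s}(x+Y_2+Y_1)}\bigm|\cF_j\bigr],\label{prod}\\
g_{t,s}(y)=f(y+b')+\frac ts\bigl\{f(y+b')-f(y+b)\bigr\}.\notag
\end{gather}
On $\mathcal O$ we have $|t/s|\,\|b-b'\|\lesssim N^{-\eps}R$, because $s\ge\nu_j/2$. Therefore
\begin{equation}\label{gder}
\|g_{t,s}^{(k)}(y)-f^{(k)}(y+b')\|\lesssim N^{-\eps}R^{2-k},\qquad2\le k\le r_0 .
\end{equation}
As $j_0$ is large, $g_{t,s}$ satisfies the assumptions of Lemma~\ref{spread}.

The gradient of the phase in \eqref{prod} at $Y_1=0$ is
\[
\alpha_{t,s}=s\,g_{t,s}'(x+Y_2)=s\,f'(x+Y_2+b')+t\bigl\{f'(x+Y_2+b')-f'(x+Y_2+b)\bigr\}.
\]
On $\mathcal O\cap\cL_j$, the coefficient of $t$ has norm $O(N^{1+\eps})$. The coefficient of $s$ has norm $O(\rho N^\eps R)$, since $\|Y_2\|\le MN^2\le MR$. Choose a non-random net $\mathcal N$ in the range of $(t,s)$, with mesh $N^{-3/2-\eps}$ in $t$ and $N^{-1/2-\eps}/(\rho R)$ in $s$. Then
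\[
|\mathcal N|\lesssim\rho N^{2+2\eps}.
\]
It is essential that this bound does not involve $n$.

On $\mathcal O\cap\cL_j$, every $\alpha_{t,s}$ lies within $O(N^{-1/2})$ of the vector $\alpha$ attached to some point of the net. The function $y\mapsto s\,g_{t,s}(x+Y_2+y)-\langle\alpha,y\rangle$ then has gradient $O(N^{-1/2})$ at $0$. By \eqref{gder} and $s\le2/N$, its $k$th derivative is $O(N^{-k/2})$ everywhere, for $2\le k\le r_0$. In \eqref{prod}, average first over the signs in $Y_1$, and apply Lemma~\ref{lin} with $\theta=N^{-\eps}$; note that $\theta/\sqrt m\asymp N^{-1/2}$. We obtain, on $\cL_j$,
\[
\Pi_j(\sigma)\lesssim\E\Bigl[\ind_{\mathcal O^c}+\ind_{\mathcal O}\sum_{(t,s)\in\mathcal N}\Psi(\alpha_{t,s})\Bigm|\cF_j\Bigr].
\]
Given $\mathcal A$, the random function $\Psi$ is independent of $\cG_j$, $Y_2$ and $(b,b')$. Put $\delta=N^{-1/2+2\eps}$, so that $m\delta^2\ge N^{2\eps}$. Since $\theta^{r_0}=N^{-20}$, the bound on $\E\Psi$ gives, on $\cL_j$,
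\begin{equation}\label{netb}
\E[\Pi_j(\sigma)\mid\cG_j]\lesssim\sum_{(t,s)\in\mathcal N}\Bigl\{N^{-20}+\P\bigl(\mathcal O,\ q(\alpha_{t,s})\le\delta\bigm|\cG_j\bigr)\Bigr\}.
\end{equation}

\emph{Case I: $\sigma\ge1/(2N)$.} Here we use the randomness of $Y_2$. Condition also on $\mathcal A,b,b'$. On $\mathcal O$, the sum $Y_2$ has at least $l=N^2/8$ terms. We have $c\le s^2l\le1$ and $slN^{2\eps}\le N^{1+2\eps}\le\delta R$. By Lemma~\ref{spread} with $L=N^\eps$, each probability in \eqref{netb} is $O(\delta^{36})=O(N^{-18+72\eps})$. This proves \eqref{far}.

\emph{Case II: $\sigma\le4\nu_j$.} Here we use the randomness of $x$. Condition on $\mathcal A,b,b',Y_2$, which are independent of $\cG_j$, and assume that $\mathcal O$ holds. Fix $(t,s)\in\mathcal N$. Split $x=x^0+x^1+x^2$ into independent sums, where $x^1$ and $x^2$ each have
\[
l'=\lfloor N^{-2\eps}\delta^2/s^2\rfloor\asymp nN^{-3-2\eps}
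\]
terms; $l'\ge1$ by \eqref{scales}. Since $g_{t,s}''$ is bounded, the event $q(\alpha_{t,s})\le\delta$ implies one of the events
\[
E_0=\bigl\{q(s\,g_{t,s}'(x^0+Y_2))\le C\delta\bigr\},\qquad E_1=\{\|x^1\|>\delta/s\},\qquad E_2=\{\|x^2\|>\delta/s\}.
\]
Each of them has probability $O(\delta^{36})$. For $E_1$ and $E_2$ this follows from \eqref{hoef}. For $E_0$ apply Lemma~\ref{spread} with $l=\lfloor s^{-2}\rfloor\lesssim n/N^2$ and $L=N^\eps$, noting that $slL^2\le2R/N\le\delta R$. Moreover, each of the three events is determined without $x^1$ or without $x^2$. Applying \eqref{conc} to the free sum gives, for $k=0,1,2$,
\[
\P(E_k\cap\cL_j)\lesssim\delta^{36}\,\frac{\rho N^{1+3\eps}R}{l'}\lesssim\frac{\rho N^{-14+77\eps}}R .
\]
Together with \eqref{netb} and \eqref{loc}, this proves \eqref{near}.

\medskip\noindent\emph{Step 4: the surviving frequencies.}
Let $\cT_J$ consist of $0$ and of all $\gamma\in R^{-1}\Z$ in $[\frac12n^{-1/5},2]$. For $j=J-1,\dots,j_0$ define
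\[
\cT_j=\Bigl\{\gamma\in\cT_{j+1}:\ \max_{|t-\gamma|\le1/R}|\phi_j(t)|\ge N^{-4}\Bigr\}.
\]
This set is $\cF_j$-measurable and contains $0$. Call $\cT_j$ \emph{clustered} if no two of its points are at a distance $\sigma$ with $\nu_j<\sigma<2^{-j}$. The set $\cT_J$ is clustered, by the choice of $J$.

If $\cT_j$ is clustered, every half-open interval of length $1/N$ contains at most $R\nu_j+1\le2N^{1+2\eps}$ of its points. Its non-zero points exceed $\nu_j$ by \eqref{scales}. Since $0\in\cT_j$, they are at least $1/N$. Hence
\begin{equation}\label{count}
|\cT_j|\lesssim N^{2+2\eps},\qquad
\sum_{\gamma\in\cT_j\setminus\{0\}}\frac1{R\gamma}\lesssim N^{1+2\eps}\sum_{k=1}^{2N}\frac N{Rk}\lesssim\frac{N^{2+3\eps}}R .
\end{equation}

Let $\mathcal B_j$ be the event that $\cL_j$ holds, $\cT_{j+1}$ is clustered and $\cT_j$ is not. On $\mathcal B_j$, two points of $\cT_j$ are at a distance $\sigma\in(\nu_j,1/N)$, and so $\Pi_j(\sigma)\ge N^{-8}$. As $\cT_{j+1}$ is clustered, either $\sigma\le4\nu_j$ or $\sigma\ge1/(2N)$. In the first case $\sigma$ belongs to a non-random set of $O(N^{1+2\eps})$ points of $R^{-1}\Z$. In the second it belongs to $\cT_{j+1}-\cT_{j+1}$, which is $\cG_j$-measurable and has $O(N^{4+4\eps})$ points. Markov's inequality with \eqref{near}, \eqref{far} and \eqref{loc} gives
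\begin{equation}\label{bad}
\P(\mathcal B_j)\lesssim\frac{\rho^2N^8}R\Bigl(N^{1+2\eps}N^{-12+79\eps}+N^{4+4\eps}N^{-16+74\eps}N^{1+3\eps}\Bigr)
\lesssim\frac{\rho^2N^{-3+81\eps}}R .
\end{equation}

\medskip\noindent\emph{Step 5: summation over the scales.}
Let $\Omega_j\in\cF_j$ be the event that $\cL_k$ holds and $\cT_k$ is clustered for all $j\le k<J$. Let $\Omega_J$ be the sure event. Put $U_j=\ind_{\Omega_j}\sum_{\gamma\in\cT_j}Z_\gamma$. The quantity to be bounded is $\E U_J$, and
\[
U_{j+1}-U_j=\ind_{\Omega_{j+1}\setminus\Omega_j}\sum_{\gamma\in\cT_{j+1}}Z_\gamma+\ind_{\Omega_j}\sum_{\gamma\in\cT_{j+1}\setminus\cT_j}Z_\gamma .
\]
For the first term we use \eqref{Zb} and the inclusion $\Omega_{j+1}\setminus\Omega_j\subset\cL_j^c\cup\mathcal B_j$. In the second term we condition on $\cF_j$: for $\gamma\in\cT_{j+1}\setminus\cT_j$, the definition of $\cT_j$ gives $|\E[Z_\gamma\mid\cF_j]|\lesssim N^{-4}/(R\gamma)$. In both terms $\cT_{j+1}$ is clustered. By \eqref{count}, \eqref{loc} and \eqref{bad},
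\[
|\E(U_{j+1}-U_j)|\lesssim\frac{N^{2+3\eps}}R\Bigl\{\E[\zeta;\cL_j^c]+\P(\mathcal B_j)+N^{-4}\P(\cL_j)\Bigr\}\lesssim\frac{\rho^2N^{-1+84\eps}}n .
\]
Since $84\eps<1$ and $N=2^j$, these bounds sum to $O(\rho^2/n)$. Finally, $j_0$ is a constant, so \eqref{Zb}, \eqref{count} and \eqref{loc} give $|\E U_{j_0}|\lesssim R^{-1}\E\zeta\lesssim1/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\bar X=X\ind\{\|X\|\le\sqrt n\}$, and let $\bar W_n$ be the corresponding normalized sum. Then $\P(\bar W_n\ne W_n)\le\beta/n$, so it suffices to treat $\bar W_n$. We also have
\begin{equation}\label{trunc}
n^{-k/2}\,\E\bigl[\|X\|^k;\|X\|>\sqrt n\,\bigr]\le\beta/n^2,\qquad k=1,2,3 .
\end{equation}

\medskip\noindent\emph{Low frequencies.}
Let $\Phi=e^{\ii\tau F}$ and $\Gamma(\tau)=|\tau|(1+|\tau|)^{-3}$. Call $V$ a \emph{hybrid} if $\sqrt n\,V$ is a sum of $n-2$, $n-1$ or $n$ independent terms, each distributed as $\bar X$ or as $G$. For $1\le k\le6$, a $k$th derivative of $\Phi$ along unit vectors has the form $C|\tau|(1+|\tau|)^5a\Phi$, with $a$ as in Lemma~\ref{general}. Hence, for any hybrid $V$ and any $y\in\HH$,
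\begin{equation}\label{der}
\|\E\Phi^{(k)}(V+y)\|\lesssim\Gamma(\tau)(1+\|y\|)^6,\qquad1\le k\le6,\quad|\tau|\le\sqrt n .
\end{equation}
For $V=G$ this holds for all $\tau$, and $|\E\Phi(G)|\lesssim(1+|\tau|)^{-8}$. In particular $|\widehat\cE|\lesssim\Gamma$, which proves the last assertion of the theorem.

Let $|\tau|\le\sqrt n$ and $\Xi(w)=\frac16\E\Phi'''(w)[X,X,X]$. We use Lindeberg's replacement. Expand $y\mapsto\E\Phi(V+y)$ to third order and bound the remainder by \eqref{der}, recalling that $\|\bar X\|\le\sqrt n$. By \eqref{trunc}, replacing $\bar X$ by $X$ in the Taylor polynomial costs $O(\Gamma(\tau)/n^2)$. Thus
\[
\E\Phi(V+\bar X/\sqrt n)-\E\Phi(V+G/\sqrt n)=n^{-3/2}\,\E\Xi(V)+O(\Gamma(\tau)/n^2),
\]
where $V$ is a hybrid with $n-1$ terms, independent of $\bar X$ and $G$. Next apply the same argument to $\Xi$, with an expansion to second order. Replacing one term of $V$ by a Gaussian changes $\E\Xi(V)$ by $O(\Gamma(\tau)n^{-3/2})$. Adding the missing $n$th Gaussian term changes it by $O(\Gamma(\tau)/n)$. So $\E\Xi(V)=\widehat\cE(\tau)+O(\Gamma(\tau)n^{-1/2})$. Write
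\[
\psi(\tau)=\E\Phi(\bar W_n),\qquad\psi_0(\tau)=\E\Phi(G)+n^{-1/2}\widehat\cE(\tau).
\]
Summing over the $n$ replacements gives $|\psi-\psi_0|\lesssim\Gamma/n$ for $|\tau|\le\sqrt n$. For $\sqrt n\le|\tau|\le3n^{4/5}$, Lemma~\ref{general} gives $|\psi(\tau)|\lesssim n^{-3}$. Also $|\psi_0(\tau)|\lesssim\tau^{-2}$. Therefore
\begin{equation}\label{low}
\int_{|\tau|\le3n^{4/5}}\frac{|\psi-\psi_0|}{|\tau|}\,d\tau+\int_{|\tau|\ge\sqrt n}\frac{|\psi_0|}{|\tau|}\,d\tau\lesssim\frac1n .
\end{equation}

\medskip\noindent\emph{Smoothing.}
Let $\Delta(z)$ be the difference in \eqref{mainbound}, with $\bar W_n$ in place of $W_n$. Fix an even probability density $\mathcal K$ whose characteristic function $\widehat{\mathcal K}$ is smooth and supported in $[-1,1]$. Put $\mathcal K_n(y)=n\mathcal K(ny)$. Then
\begin{equation}\label{smoothing}
\|\Delta\|_\infty\le2\|\Delta*\mathcal K_n\|_\infty+C/n .
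\end{equation}
Indeed, choose $d\asymp1/n$ such that $\mathcal K_n$ gives mass $3/4$ to $[-d,d]$. The function $\Delta$ is a non-decreasing function minus a Lipschitz one. Hence $\Delta*\mathcal K_n(z+d)\ge\frac34\Delta(z)-Cd-\frac14\|\Delta\|_\infty$. The symmetric upper bound holds at $z-d$, and \eqref{smoothing} follows.

\medskip\noindent\emph{High frequencies.}
By the inversion formula,
\[
\Delta*\mathcal K_n(z)=\frac\ii{2\pi}\int e^{-\ii\tau z}\,\{\psi(\tau)-\psi_0(\tau)\}\,\widehat{\mathcal K}(\tau/n)\,\frac{d\tau}\tau .
\]
Let $\chi_0\colon\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. Put $\omega(t)=\widehat{\mathcal K}(t)\chi_0(n^{1/5}t)/t$. By \eqref{low}, and by complex conjugation for negative $\tau$,
\[
|\Delta*\mathcal K_n(z)|\lesssim\frac1n+\Bigl|\int\omega(t)\,\E e^{\ii t(nF(\bar W_n)-nz)}\,dt\Bigr| .
\]
Lemma~\ref{reduce} gives $\sqrt n\,\bar W_n=S+T$ outside an event of probability $e^{-cn}$. Here $S$ is conditionally a sum of $n'=\lceil n/12\rceil$ bounded terms. Apply Theorem~\ref{high} conditionally, with $n'$ in place of $n$, to $f(y)=nF((y+T)/\sqrt n)$ and a constant multiple of $\omega$. The support condition holds because $2n^{-1/5}\ge(n')^{-1/5}$. By \eqref{smooth}, $\rho\lesssim1+\|T\|/\sqrt n$, which has a bounded second moment. The exceptional event contributes $O(e^{-cn}\log n)$. Thus the last integral is $O(1/n)$, and \eqref{smoothing} completes the proof.
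\end{proof}

\begin{proof}[Proof of Corollary~\ref{wilks}]
Let $Q$ and $P$ be the quadratic and cubic terms of the Taylor expansion of $h$ at $0$. Let $\chi_1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small constant $d>0$ put
\[
\tilde h(y)=Q(y)+\chi_1(\|y\|^2/d^2)\{h(y)-Q(y)\},\qquad F(w)=n\tilde h(w/\sqrt n),\qquad D=F-Q .
\]
By Chebyshev's inequality, the statistic equals $F(W_n)$ outside an event of probability $O(1/n)$. We have $\|\tilde h''-Q''\|\le Cd$ everywhere, with $C$ independent of $d$. So, for $d$ small, all the functionals $F_\vartheta=Q+\vartheta D$, $0\le\vartheta\le1$, satisfy \eqref{smooth} and \eqref{curv} with constants independent of $n$. By Taylor's formula, for $0\le k\le r$,
\[
\|D^{(k)}(w)\|\lesssim n^{-1/2}(1+\|w\|)^3,\qquad\|(D-n^{-1/2}P)^{(k)}(w)\|\lesssim n^{-1}(1+\|w\|)^4 .
\]
Since $P$ is odd and $Q$ is even, expansion in $\vartheta$ gives
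\begin{align*}
\E e^{\ii\tau F(G)}-\E e^{\ii\tau Q(G)}
&=\ii\tau\,\E\bigl[(D-n^{-1/2}P)e^{\ii\tau Q}\bigr](G)
-\tau^2\!\int_0^1\!(1-\vartheta)\,\E\bigl[D^2e^{\ii\tau F_\vartheta}\bigr](G)\,d\vartheta,\\
\widehat\cE(\tau)&=\frac{\ii\tau}6\int_0^1\E\bigl(De^{\ii\tau F_\vartheta}\bigr)'''(G)[X,X,X]\,d\vartheta .
\end{align*}
By Lemma~\ref{general}, these are $O(\Gamma(\tau)/n)$ and $O(\Gamma(\tau)/\sqrt n)$, respectively. The function $\Gamma(\tau)/|\tau|$ is integrable. Hence the distribution functions of $F(G)$ and $Q(G)$ differ by $O(1/n)$, and $n^{-1/2}\cE=O(1/n)$. Now apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{convex}]
Let $F_1=\|\cdot\|_K^2$ and $F_2=\frac14+c\|\cdot\|^2$, where $c>0$ is such that $c\|\cdot\|^2\le F_1/4$. Let $\varrho$ be a smooth convex function with $\varrho(y)=|y|$ for $|y|\ge1/8$. Put
\[
F=\tfrac12\{F_1+F_2+\varrho(F_1-F_2)\}.
\]
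Then $F=F_2$ near $0$ and $F=F_1$ where $F_1\ge1/2$, while $F<1$ where $F_1\le1/2$. So $\{F\le t^2\}=tK$ for $t\ge1$. Condition \eqref{smooth} follows from the homogeneity of $F_1$. Since $|\varrho'|\le1$ and $\varrho''\ge0$, the Hessian of $F$ dominates a convex combination of $F_1''$ and $F_2''$. It is therefore uniformly positive definite, which gives \eqref{curv} with a multiple of $\kappa$. Theorem~\ref{main} applies. If $K$ is symmetric, then $F$ is even and $\cE=0$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{compar} and~\ref{band}]
Corollary~\ref{band} is immediate from Theorem~\ref{main}. In Corollary~\ref{compar} we may assume that $\|\av\|\le1$. Then Theorem~\ref{main} applies both to $F$ and to $F(\cdot-\av)$. Since $F$ is even, $\E\Phi'(G)=0$ and $\E\Xi(G)=0$. Thus \eqref{der} gives
\[
|\E\Phi(G-\av)-\E\Phi(G)|\lesssim\Gamma(\tau)\|\av\|^2,\qquad|\E\Xi(G-\av)|\lesssim\Gamma(\tau)\|\av\| .
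\]
Let $G_\vartheta\sim\mathcal N(0,(1-\vartheta)\Sigma+\vartheta\widetilde\Sigma)$. It contains an independent summand distributed as $G_0/\sqrt2$ or as $G_1/\sqrt2$. Lemma~\ref{general}, with $l=n/2$ and $n\to\infty$, gives $\|\E\Phi''(G_\vartheta)\|\lesssim\Gamma(\tau)$. Hence
\[
|\E\Phi(G_1)-\E\Phi(G_0)|=\frac12\Bigl|\int_0^1\operatorname{tr}\bigl\{(\widetilde\Sigma-\Sigma)\,\E\Phi''(G_\vartheta)\bigr\}\,d\vartheta\Bigr|\lesssim\Gamma(\tau)\|\Sigma-\widetilde\Sigma\|_1 .
\]
Integrate these three bounds against $d\tau/|\tau|$, and use $\|\av\|/\sqrt n\le\|\av\|^2+1/n$.
\end{proof}

\appendix

\section{Technical results}\label{tech}

In this appendix the summands $\xi_i=u_i+\eta_iv_i$ are bounded, and constants depend only on $M,B,\kappa$.

\begin{lemma}\label{lin}
Let $m\ge1$ and $0<\theta\le1$. Let $\mathcal U$ be the $\sigma$-field generated by $(u_i,v_i)_{i\le m}$. There is a $\mathcal U$-measurable random function $\Psi$ on $\HH$ with
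\[
\E\Psi(\alpha)\lesssim\theta^{r_0}+e^{-cm\,q(\alpha)^2},
\]
such that $|\E[a(S_m)e^{\ii\langle\alpha,S_m\rangle}\mid\mathcal U]|\le\Psi(\alpha)$ for all $\alpha$ and all complex functions $a\in C^{r_0}(\HH)$ satisfying
\begin{equation}\label{amp}
\|a^{(k)}(y)\|\le(\theta/\sqrt m)^k\,(1+\|y\|/\sqrt m)^{k+6},\qquad0\le k\le r_0 .
\end{equation}
Moreover, let $\varphi$ be a real function with $\|\varphi'(0)\|\lesssim\theta/\sqrt m$ and $\sup_y\|\varphi^{(k)}(y)\|\lesssim(\theta/\sqrt m)^k$ for $2\le k\le r_0$. Then a constant multiple of $e^{\ii\varphi}$ satisfies \eqref{amp}, even with the exponent $k$ in place of $k+6$.
\end{lemma}

\begin{proof}
Split $\{1,\dots,m\}$ into sets $A_1,\dots,A_{r_0}$ of size at least $\lfloor m/r_0\rfloor$, and let $Y_1,\dots,Y_{r_0}$ be the corresponding sums. Put $w=(1+\sum_p\|Y_p\|/\sqrt m)^{2r_0+6}$. Then $\E w^2\lesssim1$ by \eqref{hoef}.

Expand $a(S_m)$ at $0$ to order $r_0-1$. The remainder is at most $\theta^{r_0}w$. The Taylor polynomial is a combination of a bounded number of terms $a^{(k)}(0)[Y_{p_1},\dots,Y_{p_k}]$ with $k<r_0$. Each such term is bounded by $w$ and omits some $Y_p$. Averaging over the signs in $A_p$ produces the factor $\prod_{i\in A_p}\cos\langle\alpha,v_i\rangle$. So we may take
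\[
\Psi(\alpha)=C\,\E[w\mid\mathcal U]\Bigl(\theta^{r_0}+\sum_{p=1}^{r_0}\prod_{i\in A_p}|\cos\langle\alpha,v_i\rangle|\Bigr).
\]
The $p$th product has second moment $(1-q(\alpha)^2)^{|A_p|}\le e^{1-mq(\alpha)^2/r_0}$, and the Cauchy--Schwarz inequality gives the bound on $\E\Psi$. The last assertion follows from the chain rule, since $\|\varphi'(y)\|\lesssim(\theta/\sqrt m)(1+\|y\|/\sqrt m)$.
\end{proof}

\begin{lemma}\label{spread}
Let $g\in C^3(\HH)$ satisfy $\|g''\|\le2B$, $\|g'''\|\le2B/R$ and $\mu_{36}(\Sigma_\xi^{1/2}g''\Sigma_\xi^{1/2})\ge\kappa/2$ everywhere. Suppose that
\[
0<|s|\le\delta,\qquad1\le l\le s^{-2},\qquad L\ge1,\qquad|s|\,lL^2\le\delta R .
\]
Then, for every $x\in\HH$,
\[
\P\bigl(q(s\,g'(x+S_l))\le\delta\bigr)\lesssim\Bigl(\frac{\delta}{|s|\sqrt l}\Bigr)^{36}+e^{-cL^2}.
\]
The same bound holds if $S_l$ is replaced by a longer sum.
\end{lemma}

\begin{proof}
The last assertion follows by conditioning. Put $A=g''(x)$ and $\alpha=s\,g'(x)+sAS_l$. If $\|S_l\|\le L\sqrt l$, then $\|s\,g'(x+S_l)-\alpha\|\le B\delta$. By \eqref{hoef}, it suffices to bound $\P(q(\alpha)\le C\delta)$.

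Let $\tilde v_1,\dots,\tilde v_{36}$ be independent copies of $v_1$, independent of $S_l$. Put $w_i=\Sigma_\xi^{1/2}A\tilde v_i$. These vectors are bounded and centred, with covariance $\frac12(\Sigma_\xi^{1/2}A\Sigma_\xi^{1/2})^2$. By the Cauchy--Binet formula, the expected determinant of their Gram matrix is $36!$ times the $36$th elementary symmetric function of the eigenvalues of this covariance. It is therefore at least $(\kappa^2/8)^{36}$. The Gram matrix is bounded, so with probability at least $c_1$ its least eigenvalue is at least $c_1$. Call such a tuple $(\tilde v_i)$ \emph{good}.

Fix $\alpha$ with $q(\alpha)\le C\delta$, and let $C_1$ be a large constant. By Chebyshev's inequality, with probability at least $c_1/2$ the tuple is good and
\begin{equation}\label{sines}
|\sin\langle\alpha,\tilde v_i\rangle|\le C_1\delta,\qquad i=1,\dots,36 .
\end{equation}
By Fubini's theorem, it remains to bound the probability of \eqref{sines} for a fixed good tuple and random $S_l$.

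Let $D=\lfloor c_2/\delta\rfloor$ for a small constant $c_2\le1/C_1$. If $D=0$ the lemma is trivial, because $|s|\sqrt l\le1$. Otherwise the Fej\'er kernel
\[
\Bigl(\frac{\sin Dy}{D\sin y}\Bigr)^2=\frac1D\sum_{|k|<D}\Bigl(1-\frac{|k|}D\Bigr)e^{2\ii ky}
\]
is at least $4/\pi^2$ when $|\sin y|\le1/D$. So the probability of \eqref{sines} is at most
\[
C\delta^{36}\sum_{\mathbf k\in\Z^{36},\ \max_i|k_i|<D}\bigl|\E e^{\ii U_{\mathbf k}}\bigr|^l,\qquad
U_{\mathbf k}=2s\Bigl\langle\xi,\,A\sum_ik_i\tilde v_i\Bigr\rangle .
\]
The variable $U_{\mathbf k}$ is centred, and $|U_{\mathbf k}|\le C|s|D\le1/2$ if $c_2$ is small. Its variance is $4s^2\|\sum_ik_iw_i\|^2\ge4c_1s^2\|\mathbf k\|^2$. Hence $|\E e^{\ii U_{\mathbf k}}|\le e^{-cs^2\|\mathbf k\|^2}$. Since $s^2l\le1$, the sum is $O((|s|\sqrt l)^{-36})$.
\end{proof}

\begin{lemma}\label{decay}
Let $f$ satisfy \eqref{adm}, and let $\|a^{(k)}(y)\|\le R^{-k}(1+\|y\|/R)^6$ for $0\le k\le r_0$. Then, for $0<|t|\le1$,
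\begin{equation}\label{dec}
\bigl|\E\,a(S_n)e^{\ii tf(S_n)}\bigr|\lesssim(1+\lambda)^{-8},\qquad\lambda=\min(n|t|,\,t^{-2}).
\end{equation}
Moreover, for $1\le l\le n$ and $d\ge\sqrt l$,
\begin{equation}\label{conc}
\sup_{x\in\HH,\ z\in\R}\P\bigl(|f(x+S_l)-z|\le d\bigr)\lesssim d/l .
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{dec} we may assume that $\lambda\ge4$. Put
\[
\theta=\lambda^{-\eps},\qquad m=\lceil\theta^2/|t|\rceil,\qquad l=\lfloor\sqrt\lambda/|t|\rfloor,\qquad\delta=\theta^{-2}|t|^{1/2}.
\]
Since $\theta^2\ge|t|$, we have $\theta/\sqrt m\asymp|t|^{1/2}\ge1/R$. Also $m+l\le2n/\lambda+n/\sqrt\lambda\le n$.

Write $S_n=S_m+x$ and condition on $x$. The function
\[
y\mapsto a(x+y)\exp\bigl\{\ii t\bigl(f(x+y)-\langle f'(x),y\rangle\bigr)\bigr\}
\]
satisfies \eqref{amp} after division by $C(1+\|x\|/R)^6$. We have $m\delta^2\ge\theta^{-2}$, and $\|x\|\le R/\theta$ outside an event of probability $O(e^{-c/\theta^2})$. So Lemma~\ref{lin} bounds the left side of \eqref{dec} by
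\[
C\lambda^{-20}+C\theta^{-6}\,\P\bigl(q(tf'(x))\le\delta\bigr).
\]
Lemma~\ref{spread} applies with $s=t$ and $L=1/\theta$, because $l\le t^{-2}$ and $|t|lL^2\le\theta^{-2}\sqrt\lambda\le\delta R$. It bounds the last probability by $C(\theta^{-2}\lambda^{-1/4})^{36}$. The total is $O(\lambda^{-9+78\eps})$, which proves \eqref{dec}.

For \eqref{conc} we use Esseen's concentration inequality: $\P(|U-z|\le d)\le Cd\int_{|t|\le1/d}|\E e^{\ii tU}|\,dt$ for any real random variable $U$. Apply \eqref{dec} to $f(x+\cdot)$ with $l$ in place of $n$. For $|t|\le l^{-1/2}$ it bounds the integrand by $C(1+l|t|)^{-8}$, and \eqref{conc} follows.
\end{proof}

\section{A bound for characteristic functions with unbounded summands}

Here we assume \eqref{mom}--\eqref{curv}, and $n$ is large. Let $n/3\le l\le n$. Let $Y_1,\dots,Y_l$ be i.i.d., distributed either as $G$ or as $\bar X=X\ind\{\|X\|\le\sqrt n\}$. Rosenthal's inequality \cite{Pi} states that $\E\|\sum U_i\|^{12}\le C\{(\sum\E\|U_i\|^2)^6+\sum\E\|U_i\|^{12}\}$ for independent centred $U_i$ in $\HH$. Since $\E\|\bar X\|^{12}\le\beta n^4$ and $\|\E\bar X\|\le\beta n^{-3/2}$, it gives
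\begin{equation}\label{rosen}
\E\|Y_1+\dots+Y_l\|^{12}\lesssim n^6 .
\end{equation}
This bound also holds for $l<n/3$.

\begin{lemma}\label{reduce}
There are a centred element $\xi$ with $\|\xi\|\lesssim1$, a $\sigma$-field $\mathcal H$ and an event $\Omega\in\mathcal H$ with $\P(\Omega^c)\le e^{-cn}$ that have the following properties. The covariance of $\xi$ satisfies \eqref{curv} with $\kappa/2$. On $\Omega$ we have $Y_1+\dots+Y_l=S+T$, where $T$ is $\mathcal H$-measurable and $\E[\|T\|^6;\Omega]\lesssim n^3$. Given $\mathcal H$, the element $S$ is a sum of $n'=\lceil n/12\rceil$ independent copies of $\xi$.
\end{lemma}

\begin{proof}
We treat $\bar X$; the Gaussian case is the same, as $\E\|G\|^4\le3\beta$. Let $X^\circ$ be $X$ conditioned on $\|X\|\le M_0$, and put $\xi=X^\circ-\E X^\circ$. By \eqref{mom}, $\|\Sigma_\xi-\Sigma\|\le C(\beta)M_0^{-2}$ for large $M_0$. Also $\|\Sigma_\xi^{1/2}-\Sigma^{1/2}\|\le\|\Sigma_\xi-\Sigma\|^{1/2}$. So we can fix $M_0=M_0(\beta,B,\kappa)$ such that $\P(\|X\|\le M_0)\ge1/2$ and $\Sigma_\xi$ satisfies \eqref{curv} with $\kappa/2$.

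Let $\Omega$ be the event that $\|X_i\|\le M_0$ for at least $n'$ indices $i\le l$. By Chernoff's bound, $\P(\Omega^c)\le e^{-cn}$. On $\Omega$, let $S$ be the sum of $X_i-\E X^\circ$ over the first $n'$ of these indices. Let $\mathcal H$ be generated by all the indicators $\ind\{\|X_i\|\le M_0\}$ and by the summands not used in $S$. The bound on $T$ follows from \eqref{rosen}, \eqref{hoef} and the triangle inequality.
\end{proof}

\begin{lemma}\label{general}
Let $V=n^{-1/2}(Y_1+\dots+Y_l)+V_0$, where $V_0$ is independent of the $Y_i$. Let $\|a^{(k)}(w)\|\le(1+\|w\|)^6$ for $0\le k\le r_0$. Then, for $0<|\tau|\le n$,
\[
\bigl|\E\,a(V)e^{\ii\tau F(V)}\bigr|\lesssim\bigl(1+\E\|V_0\|^6\bigr)\bigl(1+\min(|\tau|,\,n^2/\tau^2)\bigr)^{-8}.
\]
In particular, $|\E\,a(G+y)e^{\ii\tau F(G+y)}|\lesssim(1+\|y\|)^6(1+|\tau|)^{-8}$ for all $\tau\in\R$ and $y\in\HH$.
\end{lemma}

\begin{proof}
Use Lemma~\ref{reduce}, and condition on $\mathcal H$ and $V_0$. On $\Omega$ put $w=V_0+T/\sqrt n$. Apply \eqref{dec} with $n'$ in place of $n$, with $t=\tau/n$ and $f(y)=nF(w+y/\sqrt n)$. The amplitude $a(w+y/\sqrt n)$ satisfies the assumption of Lemma~\ref{decay} after division by $(1+\|w\|)^6$. By \eqref{rosen} and the Cauchy--Schwarz inequality, $\Omega^c$ contributes at most $Ce^{-cn}(1+\E\|V_0\|^6)$. This proves the first bound. For the second, take Gaussian $Y_i$ and $l=n$, and let $n\to\infty$.
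\end{proof}

\end{document}
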